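\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\cH}{\mathcal{H}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\title[Gel'fand's problem with three sensors]{Uniqueness and stability in Gel'fand's inverse problem with three point sensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed negatively curved manifold, of any dimension, is determined among such manifolds by its heat kernel between three points, for almost every choice of the points. The data are three functions of one variable, and the metric need not be generic. In terms of the wave kernel the determination is H\"older stable. We also prove that an arbitrary closed manifold is determined by the Taylor series of its heat kernel at one point.
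\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the recovery of a closed Riemannian manifold $(M,g)$ from measurements of heat or of waves at finitely many points. All manifolds are smooth, connected and of dimension at least two, and $n=\dim M$.

Write $\Delta_g\ge0$ for the Laplacian. A point source at $y\in M$ generates the solutions of
\[
\left\{\begin{array}{l}(\partial_t+\Delta_g)H=0,\\ H|_{t=0}=\delta_y,\end{array}\right.
\qquad
\left\{\begin{array}{l}(\partial_t^2+\Delta_g)W=0,\\ W|_{t=0}=0,\quad \partial_tW|_{t=0}=\delta_y.\end{array}\right.
\]
If $E_\lambda$ is the kernel of the projector on the eigenspace of $\lambda$, a sensor at $x$ records
\[
H_g(t,x,y)=\sum_\lambda e^{-t\lambda}E_\lambda(x,y),\qquad W_g(t,x,y)=\sum_\lambda\frac{\sin(t\sqrt\lambda)}{\sqrt\lambda}E_\lambda(x,y).
\]
For fixed $x,y$, each of these functions of $t$ determines the other. The data of a triple $\bx=(x_1,x_2,x_3)\in M^3$ are
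\[
\cH(g,\bx):=\big(H_g(t,x_a,x_b)\big)_{t>0,\ 1\le a<b\le3}.
\]
We measure errors in the wave data with the norm $\|W\|_*:=\|e^{-\langle t\rangle}W\|_{H^{-n}(\R)}$, where $\langle t\rangle=(1+t^2)^{1/2}$.

\medskip

In dimension one, spectral data at a single point determine a Sturm--Liouville operator, by the theorems of Borg and Marchenko \cite{Bo,Ma}. The problem in higher dimensions goes back to Gel'fand. It was solved by Belishev and Kurylev \cite{BK} with the boundary control method and Tataru's unique continuation theorem \cite{Ta}; see \cite{KKL}. On closed manifolds it suffices to have sensors on a hypersurface \cite{KrKL} or on an open set \cite{HLOS}. Lassas and Oksanen \cite{LO} used the signals exchanged between three disjoint open pieces of a boundary. All these results need a continuum of sensors. From finite spectral data on a ball one obtains an approximation of the manifold, with an error of $\log\log$ type \cite{BKL}.

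With no sensor, only the eigenvalues remain, and they do not determine a negatively curved manifold \cite{Vi,Su}. There are even planar domains that sound the same when struck at special points \cite{BCDS}. Wyman and Xi \cite{WX} study what the data at one point reveal about its position in a known manifold. In negative curvature, the strongest recent results that we know for unmarked spectra are local or concern special metrics. DeWitt, Durham, Marshall Reber and O'Hare \cite{DDRO} prove local rigidity for metrics whose length spectrum is exponentially separated. Drach and Kaloshin \cite{DK} show that a sparsity property of this kind is prevalent, and Humbert \cite{Hu} treats hyperbolic surfaces. The marked length spectrum determines a negatively curved surface \cite{Cr,Ot}. For $n\ge3$ this is known locally \cite{GL}, and the global statement is the Burns--Katok conjecture.

The question is thus whether finitely many point sensors can determine a manifold exactly. We know of no published result of this kind for an open set of metrics. We answer it for all negatively curved manifolds. The case $n\ge3$ is the main one, because there even marked travel times are not known to suffice.

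\subsection{Uniqueness}

\begin{theorem}\label{t:main}
Let $(M,g)$ be a closed manifold of negative sectional curvature. There is a set $Z\subset M^3$ of measure zero such that the following holds for $\bx\notin Z$. If $(M',g')$ is a closed manifold of negative sectional curvature, $\bx'\in(M')^3$ and
\[
\cH(g',\bx')=\cH(g,\bx),
\]
then there is an isometry $M\to M'$ that sends $\bx$ to $\bx'$.
\end{theorem}

Nothing is assumed about the dimension or topology of $M'$, the position of $\bx'$, or the multiplicities of lengths and eigenvalues. In particular the theorem applies to the isospectral examples of \cite{Vi,Su} that are negatively curved. We do not know whether one or two sensors suffice in general, or whether the curvature assumption on $M'$ can be dropped.

The last step of the proof needs no assumption on the curvature. A smooth function is \emph{flat} at a point if it vanishes there to infinite order.

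\begin{theorem}\label{t:jets}
Let $(M,g)$ and $(M',g')$ be closed manifolds and let $x_1,x_2,x_3\in M$, not necessarily distinct. Let $\phi_a$ be a diffeomorphism from a neighbourhood of $x_a$ onto an open subset of $M'$. Assume that for all $t>0$ and $a<b$ the function
\[
(y,z)\mapsto H_g(t,y,z)-H_{g'}(t,\phi_a(y),\phi_b(z))
\]
is flat at $(x_a,x_b)$. Then there is an isometry $\Phi:M\to M'$ with $\Phi(x_a)=\phi_a(x_a)$ for all $a$.
\end{theorem}

When the three points and the three maps coincide, this says that the Taylor series of the heat kernel at $(x,x)$ determines the manifold.

\subsection{Stability}

\begin{theorem}\label{t:stab}
Let $(M,g)$ be as in Theorem \ref{t:main}. For almost every $\bx\in M^3$ and every $C^\infty$-compact set $\mathcal K$ of negatively curved metrics on $M$, there is $C>0$ such that for all $g'\in\mathcal K$ and $\bx'\in M^3$,
\begin{multline*}
\inf_{\psi\in{\rm Diff}(M)}\Big(\|\psi^*g'-g\|_{C^0}+\sum_a d_g(\psi^{-1}(x'_a),x_a)\Big)\\
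\le C\max_{a<b}\|W_g(\cdot,x_a,x_b)-W_{g'}(\cdot,x'_a,x'_b)\|_*^{\frac1{2n+4}}.
\end{multline*}
\end{theorem}

\subsection{Method of proof}

We start from the way Arnaiz and Guillarmou \cite{AG} deal with trapped rays in the Dirichlet-to-Neumann problem. They lift waves to the universal cover and keep only geodesics of length at most $T$. Two such geodesics with the same endpoints, in different homotopy classes, have directions at least $e^{-CT}$ apart. Discarding the longer geodesics costs an exponentially small error. This error is absorbed by interpolation, with $T$ chosen according to the size of the unknown.

On a closed manifold every ray is trapped, and the same two devices serve a new purpose. The difference of two directions is the gradient of the difference of two travel times. So the travel times are exponentially separated for almost every position of the sensors, whatever the metric. The truncation then shows that a perturbation of size $\eta$ is seen by arcs of length $\kappa\log(1/\eta)$, and these are too short to be confused with each other. For closed geodesics, a finite Livshits theorem is combined with separation of lengths in \cite{DDRO}. Section \ref{s:xray} is a version for arcs, and we claim no novelty for that mechanism.

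These arguments are local, and the main new step makes them global. Suppose that uniqueness fails on a set of triples that is not null. At a density point of this set we expand the competing manifold in powers of the displacement of the sensors. Moving a sensor changes all travel times by a bounded amount, while a true change of metric has an effect that grows linearly with the length. Hence the competing metric is constant to infinite order, and only its sensors move. The two heat kernels then have the same Taylor series, and Theorem \ref{t:jets} applies. Varying a generic object together with its competitor is an idea we know from Wolpert \cite{Wo}. The proof of Theorem \ref{t:jets} combines the three-set argument of \cite{LO}, the boundary control method, and a theorem of Lebeau \cite{Le}.

\medskip
\noindent\textbf{Notation.} The positive constants $C,c$ may vary between occurrences. They never depend on the arc under consideration.

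\section{Geometric setting and separation of travel times}

Let $(M,g)$ be closed with sectional curvatures in $[-\kappa_1^2,-\kappa_0^2]$, where $\kappa_0>0$. Let $\widetilde M$ be its universal cover, $d$ the distance on $\widetilde M$, and $\Gamma$ the deck group. We use three standard facts.
\begin{itemize}
\item[(G1)] Suppose that the endpoints of a segment $c_1:[0,L]\to\widetilde M$ are within distance $R$ of those of a segment $c_2$. Then $c_2$, prolonged if necessary, has a unit speed parametrization for which $\dot c_1(t)$ and $\dot c_2(t)$ are at distance at most $C_Re^{-c\min(t,L-t)}$ for $t\in[0,L]$.
\item[(G2)] For $x,y\in\widetilde M$, the pairs formed by the initial and final velocities of the segments $[x,\gamma y]$, $\gamma\in\Gamma$, are dense in $S_xM\times S_yM$. This follows from the density of closed geodesics.
\item[(G3)] A ball of radius $T$ contains at most $Ce^{(n-1)\kappa_1T}$ points of an orbit of $\Gamma$.
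\end{itemize}

Given a triple $\bx$ of distinct points of $M$, we fix lifts of its points, and we lift nearby triples nearby. An \emph{arc} of \emph{type} $(a,b)$, with $a<b$, is a symbol $\alpha=(a,b,\gamma)$ with $\gamma\in\Gamma$. It stands for the segment $[x_a,\gamma x_b]$, whose length is
\[
\ell_\alpha(g,\bx):=d(x_a,\gamma x_b).
\]

\begin{lemma}\label{l:dist}
For $m\ge1$ and $d_0>0$, the derivatives of order $m$ of $d$ are bounded on $\{(y,z)\in\widetilde M^2: d(y,z)\ge d_0\}$.
\end{lemma}

\begin{proof}
By cocompactness we may assume $L=d(y,z)\ge1$. Use Fermi coordinates $(t,u)$ along the line through $y=(0,0)$ and $z=(L,0)$. Nearby geodesics are graphs solving $u''=F(t,u,u')$, where $F$ has uniformly bounded derivatives near $u=u'=0$. The linearization at $u=0$ is $u''+R(t)u$, with $R(t)\le-\kappa_0^2$. Looking at a maximum of $|u|$ gives
\[
\|u\|_\infty\le\max\big(|u(0)|,\,|u(L)|,\,\kappa_0^{-2}\|u''+Ru\|_\infty\big).
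\]
So the linear Dirichlet problem is invertible on $C^2([0,L])$, uniformly in $L$. By the implicit function theorem, $u$ is a function of $(u(0),u(L))$ in a ball of fixed radius, with uniformly bounded derivatives of each order.

Continue $u$ slightly beyond $[0,L]$. For $t_1$ near $0$ and $t_2$ near $L$, the map
\[
(t_1,u(0),t_2,u(L))\mapsto(t_1,u(t_1),t_2,u(t_2))
\]
has uniformly bounded derivatives, and its differential at the base point is the identity. Inverting it shows that the end velocities of a segment are uniformly smooth functions of its endpoints. Up to sign, these velocities are the components of $\nabla d$.
\end{proof}

Put $\nu=2n\kappa_1+1$. A triple $\bx$ of distinct points is \emph{separated} if there is $c>0$ such that any two distinct arcs of the same type satisfy
\[
|\ell_\alpha(g,\bx)-\ell_\beta(g,\bx)|\ge c\,e^{-\nu\max(\ell_\alpha(g,\bx),\,\ell_\beta(g,\bx))}.
\]

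\begin{lemma}\label{l:sep}
Almost every triple is separated.
\end{lemma}

\begin{proof}
Fix $y\in\widetilde M$ and a closed coordinate cube $B$ disjoint from $\Gamma y$. Let $\iota>0$ be the least distance between two points of $\Gamma y$. Take distinct points $y_1,y_2\in\Gamma y$ within distance $T$ of $B$, and put $F=d(\cdot,y_1)-d(\cdot,y_2)$. If $v_1,v_2$ are the unit vectors at $x\in B$ pointing to $y_1,y_2$, then $\nabla F(x)=v_2-v_1$. The growth bound for Jacobi fields gives
\[
\iota\le d(y_1,y_2)\le|F(x)|+Ce^{\kappa_1T}|v_1-v_2|.
\]
Thus $|\nabla F|\ge ce^{-\kappa_1T}$ wherever $|F|\le\iota/2$.

The Hessian of $F$ is uniformly bounded on $B$ by Lemma \ref{l:dist}. Cut $B$ into cubes whose side is a small multiple of $e^{-\kappa_1T}$, and let $s\le\iota/2$. On a cube that meets $\{|F|\le s\}$, some coordinate derivative of $F$ has constant sign and modulus at least $ce^{-\kappa_1T}$. Hence $B\cap\{|F|\le s\}$ has measure at most $Cse^{2\kappa_1T}$.

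By (G3), the union of these sets over all pairs $y_1,y_2$ has measure at most $Cse^{2n\kappa_1T}$. For $s=e^{-\nu T}$ this is summable over large integers $T$. The Borel--Cantelli lemma and Fubini's theorem finish the proof.
\end{proof}

Put $\delta=1/(2\nu)$. Let $\bx$ be separated and $C_1>0$. For $\eta$ small enough and arcs $\alpha,\beta$ of the same type,
\begin{equation}\label{e:match}
\ell_\alpha(g,\bx)\le\delta\log\tfrac1\eta,\quad|\ell_\alpha(g,\bx)-\ell_\beta(g,\bx)|\le C_1\eta\log\tfrac1\eta\quad\Longrightarrow\quad\alpha=\beta,
\end{equation}
because distinct arcs would have lengths at least $c\eta^{1/2}$ apart.

\section{The X-ray transform on short arcs}\label{s:xray}

Fix a closed negatively curved manifold $(N,g_0)$ and a triple $\bp$ of distinct points of $N$, not necessarily separated. A \emph{perturbation} is a pair $h=(f,\bv)$, where $f$ is a symmetric $2$-tensor and $\bv\in\bigoplus_aT_{p_a}N$. We write $\bv$ for $(0,\bv)$, and $\bp+\bv$ for the triple $(\exp_{p_a}v_a)_a$. We call $h$ \emph{solenoidal} if ${\rm div}_{g_0}f=0$. Put
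\[
\|h\|_k=\|f\|_{C^k}+|\bv|,\qquad L_\alpha(h)=\ell_\alpha(g_0+f,\bp+\bv),\qquad|\alpha|=L_\alpha(0).
\]
The lengths $|\alpha|$ are bounded below by a positive constant. For small $h$,
\begin{equation}\label{e:lip}
\big|L_\alpha(h)-|\alpha|\big|\le C|\alpha|\,\|h\|_0.
\end{equation}
If $\alpha$ has type $(a,b)$ and is parametrized by arc length, the differential of $L_\alpha$ at $0$ is
\[
I_\alpha h=\frac12\int_0^{|\alpha|}f(\dot\alpha,\dot\alpha)\,dt+\langle v_b,\dot\alpha(|\alpha|)\rangle-\langle v_a,\dot\alpha(0)\rangle.
\]
By (G2), the linear forms $\bv\mapsto I_\alpha\bv$ of type $(a,b)$ span the dual of $T_{p_a}N\oplus T_{p_b}N$.

We quote two results. Let $I_2f(\omega)$ be the average of $f(\dot\omega,\dot\omega)$ over a closed geodesic $\omega$.
\begin{itemize}
\item[(X1)] There are $C>0$ and $\theta\in(0,1]$ such that $\|f\|_{C^0}\le C\sup_\omega|I_2f(\omega)|^\theta$ whenever ${\rm div}_{g_0}f=0$ and $\|f\|_{C^1}\le1$. This is the stability estimate of \cite{GL}, stated there with a negative Sobolev norm on the left, interpolated with the $C^1$ bound. See also \cite{GoL}.
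\item[(X2)] Given $k$ and $\varepsilon>0$, let $(g',\bp')$ be close enough to $(g_0,\bp)$, in the $C^\infty$ topology for the metric. Then $(g',\bp')$ is isometric to $(g_0+f,\bp+\bv)$ for a smooth solenoidal perturbation $h$ with $\|h\|_k\le\varepsilon$. This is the solenoidal form of Ebin's slice theorem; see \cite{Eb,GL}. The gauge condition is elliptic, so the diffeomorphism is smooth.
\end{itemize}

\begin{lemma}\label{l:taylor}
If $h$ is smooth and $\|h\|_2+|\bw|$ is small enough, then for all arcs $\alpha$
\[
|L_\alpha(h+\bw)-L_\alpha(\bw)-I_\alpha h|\le C|\alpha|\,\|h\|_2\big(\|h\|_2+|\bw|\big).
\]
\end{lemma}

\begin{proof}
By polarization and Taylor's formula, it suffices to bound $\partial_t^2L_\alpha(h+th_1)|_{t=0}$ by $C|\alpha|\|h_1\|_2^2$ when $\|h\|_2$ is small. Pull back by diffeomorphisms that depend smoothly on $\bv$ and send $\bp$ to $\bp+\bv$. We are then differentiating the length $L$ of an arc with fixed endpoints, for uniformly negatively curved metrics $g_t$ with
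\[
\|\dot g\|_{C^1}\le C\|h_1\|_2,\qquad\|\ddot g\|_{C^0}\le C\|h_1\|_2^2.
\]
The normal variation field $Y$ of the arc vanishes at both ends and solves $Y''+RY=O(\|\dot g\|_{C^1})$. Pairing this with $Y$ and using $R\le-c$ gives $\|Y\|_{H^1}\le C\sqrt L\,\|\dot g\|_{C^1}$. Differentiating $\dot L=\frac12\int\dot g(\dot\alpha,\dot\alpha)$ then gives $|\ddot L|\le CL(\|\dot g\|_{C^1}^2+\|\ddot g\|_{C^0})$.
\end{proof}

\begin{lemma}\label{l:trunc}
There are $C,c_0>0$ such that the following holds for every solenoidal perturbation $h=(f,\bv)$ of class $C^1$.
\begin{itemize}
\item[(i)] If $\|h\|_1\le1$ and $|I_\alpha h|\le\varepsilon$ for all $|\alpha|\le T$, then $\|h\|_0\le C(\varepsilon+e^{-c_0T})^\theta$.
\item[(ii)] If $\sup_\alpha|I_\alpha h|<\infty$, then $f=0$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $\|h\|_1\le1$, that $\varepsilon\le1$ and that $T$ is large. Choose a vector field $V$ on $N$ with $V(p_a)=v_a$ and $\|V\|_{C^2}\le C$. The function $F(x,w)=\frac12f_x(w,w)+\langle\nabla_wV,w\rangle$ on $SN$ has Lipschitz norm at most $C$. For $y,z\in\widetilde N$, let $D(y,z)$ be its integral along $[y,z]$. Then $I_\alpha h=D(p_a,\gamma p_b)$ for $\alpha=(a,b,\gamma)$.

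Let $d(y,y')$ and $d(z,z')$ be at most $R=2\,{\rm diam}N+1$, and put $L=d(y,z)$. We claim that
\begin{gather}
|D(y,z)-D(y',z')|\le C,\label{e:D1}\\
|D(y,z)-D(y',z)-D(y,z')+D(y',z')|\le Ce^{-cL}.\label{e:D2}
\end{gather}
The first bound follows from (G1). For the second we may take $L$ large. Let $o$ be the midpoint of $[y,z]$. By (G1), each segment $[y^*,z^*]$ with $y^*\in\{y,y'\}$ and $z^*\in\{z,z'\}$ has a point $o^*$ within $Ce^{-cL}$ of $o$. By convexity of the distance, the unit tangent vectors of $[y^*,o^*]$ and $[y^*,o]$ stay within $Cd(o,o^*)$ of each other. The same holds on the side of $z^*$. Hence
\[
D(y^*,z^*)=D(y^*,o)+D(o,z^*)+O(Le^{-cL}).
\]
The main terms cancel in \eqref{e:D2}.

Now lift a closed geodesic $\omega$ to $\widetilde N$. Choose lifts $y_i$ of $p_1$ and $z_i$ of $p_2$ within ${\rm diam}N$ of $\omega(i)$, and put $D_{i,j}=D(y_i,z_j)$. The term involving $V$ integrates to zero over $\omega$, so \eqref{e:D1} gives
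\[
\lim_{j\to\infty}j^{-1}D_{0,j}=\tfrac12I_2f(\omega).
\]
With (X1) this proves (ii).

For (i), let $m=\lfloor T-R\rfloor$. For $j\ge m$,
\[
D_{0,j+1}-D_{0,j}=D_{j-m,j+1}-D_{j-m,j}+\sum_{i=0}^{j-m-1}\big(D_{i,j+1}-D_{i,j}-D_{i+1,j+1}+D_{i+1,j}\big).
\]
The first two terms come from arcs of length at most $T$, and the sum is $O(e^{-c_0T})$ by \eqref{e:D2}. Averaging over $j$ gives $|I_2f(\omega)|\le C(\varepsilon+e^{-c_0T})$, and (X1) bounds $\|f\|_{C^0}$. Finally, finitely many of the forms $\bv\mapsto I_\alpha\bv$ span, so $|\bv|\le C(\varepsilon+\|f\|_{C^0})$.
\end{proof}

The next lemma is the absorption step.

\begin{lemma}\label{l:absorb}
For each $\kappa\in(0,1/2]$ there are $K\in\mathbb N$ and $\eta_0>0$ with the following property. Let $h$ be smooth and solenoidal with $\|h\|_K\le1$ and $0<\eta:=\|h\|_0\le\eta_0$, and let $|\bw|\le\eta^\kappa$. Then some arc with $|\alpha|\le\kappa\log(1/\eta)$ satisfies
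\[
|L_\alpha(h+\bw)-L_\alpha(\bw)|>\eta^{1+\kappa}.
\]
\end{lemma}

\begin{proof}
Take $K\ge4$. Interpolation gives $\|h\|_2\le C_K\eta^{1-2/K}$. If the conclusion fails, Lemma \ref{l:taylor} gives
\[
|I_\alpha h|\le C\eta^{1-2/K}\eta^{\kappa/2}\qquad\text{for }|\alpha|\le\kappa\log(1/\eta).
\]
Lemma \ref{l:trunc}(i), applied to $h/(C_K\eta^{1-2/K})$, yields $\eta^{2/K}\le C(\eta^{\kappa/2}+\eta^{c_0\kappa})^\theta$. This is false for small $\eta$ once $2/K<\theta\kappa\min(1/2,c_0)$.
\end{proof}

\section{Geometrical optics on the universal cover}

Let $(M,g)$ be closed and negatively curved. By finite speed of propagation, $W_g(t,x,y)$ is the locally finite sum $\sum_\gamma\widetilde W(t,x,\gamma y)$, where $\widetilde W$ is the wave kernel of $\widetilde M$. Let $\chi_+^a(s)=s_+^a/\Gamma(a+1)$, continued analytically in $a$. Thus $\chi_+^{-1}$ is the Dirac mass and $\chi_+^a*\chi_+^b=\chi_+^{a+b+1}$.

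The Hadamard parametrix is global on $\widetilde M$; see \cite{Be} and \cite[Chapters 2 and 3]{So}. For $t>0$ and $d=d(x,y)$,
\begin{equation}\label{e:had}
\widetilde W(t,x,y)=\sum_{j=0}^Ju_j(x,y)\,\chi_+^{j-\frac{n-1}2}(t^2-d^2)+\rho_J(t,x,y).
\end{equation}
The remainder vanishes for $t\le d$, and it has any prescribed finite regularity if $J$ is large. For large $J$ one has
\begin{equation}\label{e:hadb}
u_0\ge ce^{-Cd},\qquad|u_j|\le Ce^{Cd},\qquad|\rho_J|+|\partial_t\rho_J|\le Ce^{Ct}.
\end{equation}
These bounds come from Gronwall's lemma and energy estimates. They involve finitely many derivatives of the curvature, so they are uniform for metrics in a $C^\infty$ neighbourhood of $g$.

For $x\ne y$ in $M$, let $\mathcal L(g,x,y)$ be the set of lengths of geodesics from $x$ to $y$.

\begin{lemma}\label{l:wave}
Let $x\ne y$.
\begin{itemize}
\item[(i)] The singular support of $W_g(\cdot,x,y)$ in $t>0$ is $\mathcal L(g,x,y)$. In particular, $H_g(\cdot,x,y)$ determines this set.
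\item[(ii)] There is $\delta_1>0$ such that the following holds for $(g',x',y')$ near $(g,x,y)$ and small $\tau>0$. If $\|W_g(\cdot,x,y)-W_{g'}(\cdot,x',y')\|_*\le\tau^{n+2}$, then every $\ell'\in\mathcal L(g',x',y')$ with $\ell'\le\delta_1\log(1/\tau)$ lies within $C\tau$ of $\mathcal L(g,x,y)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{e:had}, since the leading coefficients $u_0$ are positive and cannot cancel.

For (ii), regard $W_g(\sqrt s,x,y)$ as a distribution in $s$ supported in $s\ge c>0$. Let $\mu$ be its convolution with $\chi_+^{(n-5)/2}$. By \eqref{e:had}, \eqref{e:hadb} and (G3),
\[
\mu=\sum_\gamma u_0(x,\gamma y)\,\delta_{d(x,\gamma y)^2}+b(s),\qquad|b(s)|\le Ce^{C\sqrt s}.
\]
Define $\mu'$ in the same way for $(g',x',y')$. Take $0\le\varphi\in C_c^\infty((-1,1))$ with $\varphi(0)=1$, and put $\varphi_\tau(s)=\varphi((s-\ell'^2)/\tau)$. If no $\ell\in\mathcal L(g,x,y)$ satisfies $|\ell^2-\ell'^2|\le\tau$, then
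\[
\langle\mu'-\mu,\varphi_\tau\rangle\ge ce^{-C\ell'}-Ce^{C\ell'}\tau.
\]
On the other hand, move the convolution onto $\varphi_\tau$, integrating by parts once since $(n-5)/2\ge-3/2$. The left side becomes the pairing of $W_{g'}-W_g$ with a test function supported in $[c,\ell'+1]$, whose $C^n$ norm is at most $Ce^{C\ell'}\tau^{-n-1}$. So the left side is at most $Ce^{C\ell'}\tau$. The two bounds are incompatible if $\delta_1$ and $\tau$ are small. Since the lengths are bounded below, (ii) follows.
\end{proof}

\section{Determination of the manifold from Taylor series}

This section proves Theorem \ref{t:jets}. Functions are real valued and the curvature is arbitrary.

\subsection{An intertwining operator}

\begin{lemma}\label{l:U}
Under the hypotheses of Theorem \ref{t:jets}, there is a unitary map $U:L^2(M')\to L^2(M)$ with $U\Delta_{g'}=\Delta_gU$, such that $Uf-f\circ\phi_a$ is flat at $x_a$ for all $f\in C^\infty(M')$ and $a=1,2,3$.
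\end{lemma}

\begin{proof}
Let $V_\lambda$ and $V'_\lambda$ be the eigenspaces of $\lambda$, possibly zero, with orthonormal bases $(e_i)$ and $(e'_i)$. For $e\in V_\lambda$, let $J_ae$ be its Taylor series at $x_a$. For $e'\in V'_\lambda$, let $J'_ae'$ be the Taylor series of $e'\circ\phi_a$ at $x_a$. These maps are injective by Aronszajn's theorem \cite{Ar}.

Each Taylor coefficient of a heat kernel is a Dirichlet series in $t$. Uniqueness of its coefficients gives
\[
\sum_iJ_ae_i\otimes J_be_i=\sum_iJ'_ae'_i\otimes J'_be'_i\qquad(a<b).
\]
Contracting one factor with linear forms shows that $J_a$ and $J'_a$ have the same range, for each $a$. So $C_a=J_a^{-1}J'_a$ is an isomorphism $V'_\lambda\to V_\lambda$, and the identity above reads $C_aC_b^*={\rm Id}$.

The pairs $(1,2)$ and $(1,3)$ give $C_2=C_3$. The pair $(2,3)$ then shows that $C_2$ is orthogonal, and so $C_1=C_2$. Let $U$ be the direct sum of these maps over $\lambda$. It is an isomorphism of the spaces of smooth functions, and eigenfunction expansions of smooth functions converge in $C^\infty$. This gives the last assertion.
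\end{proof}

\subsection{Proof of Theorem \ref{t:jets}}

We use the following unique continuation property. Let $u$ be a smooth solution of $(\partial_t^2+\Delta_g)u=0$ such that $u(t,\cdot)$ is flat at $x$ for all $|t|<r$. By Lebeau's theorem \cite{Le} (see also \cite{Ve}), $u$ vanishes in a neighbourhood of $(-r,r)\times\{x\}$. By Tataru's theorem \cite{Ta,KKL}, $u(0,\cdot)$ then vanishes on the ball $B(x,r)$.

Call $x\in M$ \emph{linked} if there is a local diffeomorphism $\phi$ such that $Uf-f\circ\phi$ is flat at $x$ for every smooth $f$. The point $x_1$ is linked. Fix $r_0>0$ smaller than both injectivity radii. We show that all points within $r_0$ of a linked point $x$ are linked. Put $x'=\phi(x)$, $\rho=d_g(x,\cdot)$ and $\rho'=d_{g'}(x',\cdot)$.

Let $r<r_0$ and $f\in C_c^\infty(\{\rho'>r\})$. For $|t|<r$, the function $\cos(t\sqrt{\Delta_{g'}})f$ vanishes near $x'$. Its image under $U$ is $\cos(t\sqrt{\Delta_g})Uf$, which is therefore flat at $x$. Hence $Uf=0$ on $\{\rho<r\}$. The same argument applies to $U^{-1}$, so $U$ maps $L^2(\{\rho'>r\})$ onto $L^2(\{\rho>r\})$. It follows that
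\begin{equation}\label{e:rad}
UF(\rho')=F(\rho)U\qquad\text{for }F\in C_c^\infty((0,r_0)).
\end{equation}

In polar coordinates $(r,\omega)$ about $x$, write the volume as $\Theta\,dr\,d\omega$ and put $\hat u=\Theta^{1/2}u$. Do the same about $x'$. By \eqref{e:rad}, the functions $\hat f(r,\cdot)$ and $\widehat{Uf}(r,\cdot)$ have the same $L^2$ norm on the unit sphere for each $r\in(0,r_0)$. So there are linear maps $U_r$, isometric for the $L^2$ norms, with $U_r\hat f(r,\cdot)=\widehat{Uf}(r,\cdot)$.

By \eqref{e:rad}, $U$ also intertwines $[\Delta_{g'},F(\rho')]$ and $[\Delta_g,F(\rho)]$. Both commutators act on $\hat u$ as $-2F'\partial_r-F''$. Therefore $U_r\partial_r\hat f=\partial_r\widehat{Uf}$. Taking $\hat f$ independent of $r$ on an interval shows that $U_r=U_0$ does not depend on $r$.

Let $A=d\phi_x$. Near $x'$, let $f$ be a homogeneous polynomial $q$ of degree $m$ in normal coordinates. Divide the identity $U_0\hat f(r,\cdot)=\widehat{Uf}(r,\cdot)$ by $r^{m+(n-1)/2}$ and let $r\to0$. Since $x$ is linked, we get $U_0q=q\circ A$ on the unit sphere. The choices $q=1$ and $q=|\cdot|^2$ show that $A$ is an isometry. By density of polynomials, $U_0$ is composition with $A$.

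Thus $Uf=b\cdot(f\circ\Phi)$ on $\{0<\rho<r_0\}$, where $\Phi=\exp_{x'}\circ A\circ\exp_x^{-1}$ and $b$ does not depend on $f$. The function $U1$ is harmonic and equals $1$ at $x$, so $b=1$. Every point of $B(x,r_0)$ is therefore linked.

Since $M$ is connected, all its points are linked. Smooth functions separate points, so the local maps $\Phi$ agree on overlaps and $Uf=f\circ\Phi$ on $M$. The map $\Phi$ intertwines the Laplacians, so it is a local isometry, and in particular it is onto. It is injective because $U$ maps $C^\infty(M')$ onto $C^\infty(M)$. Finally, $\Phi(x_a)=\phi_a(x_a)$ by Lemma \ref{l:U}. \qed

\section{Determination of the manifold from three points}

This section proves Theorem \ref{t:main}. Let $Z_0$ be the set of separated triples for which its conclusion fails. By Lemma \ref{l:sep} it suffices to show that $Z_0$ is null. We assume that it is not.

\subsection{Preliminary estimates}

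Working in a chart, call a set $S$ \emph{thick} at $\bx$ if ${\rm dist}(\bx+rw,S)=o(r)$ as $r\to0$, for every vector $w$. Every set, measurable or not, is thick at almost all of its points. This is the Lebesgue density theorem applied to its closure.

For each $\by\in Z_0$, choose a competitor $(M',g',\by')$ that violates the conclusion of the theorem. There are countably many diffeomorphism classes of closed manifolds. So we may take the competitors in a fixed second countable space, with the $C^\infty$ topology on metrics. For each member $\mathcal U$ of a countable base, the set of $\by\in Z_0$ whose competitor lies in $\mathcal U$ is thick at almost all of its points. We can therefore fix $\bx\in Z_0$ such that this set is thick at $\bx$ for every neighbourhood $\mathcal U$ of the competitor of $\bx$.

Call this competitor $(N,g_0,\bp)$. The points $p_a$ are distinct, because $H_g(t,x_a,x_b)\to0$ as $t\to0$. We use the notation of Section \ref{s:xray} on $N$. From now on, thick means thick at $\bx$, and we write $\ell_\beta(\by)=\ell_\beta(g,\by)$ for arcs of $M$.

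A \emph{partner} of $\by$ is a smooth solenoidal perturbation $h=(f,\bv)$, small enough in $C^2$ for $g_0+f$ to be negatively curved, with $\cH(g_0+f,\bp+\bv)=\cH(g,\by)$. By (X2), for all $k$ and $\varepsilon>0$,
\begin{equation}\label{e:thick}
\{\by:\ \by\text{ has a partner with }\|h\|_k\le\varepsilon\}\quad\text{is thick.}
\end{equation}
By Lemma \ref{l:wave}(i) and separation, each arc $\alpha$ of $N$ determines a unique arc $\sigma\alpha$ of $M$, of the same type, with $\ell_{\sigma\alpha}(\bx)=|\alpha|$. The map $\sigma$ is onto.

\begin{lemma}\label{l:match}
Let $\eta$ be small, and let $h$ be a partner of $\by$ with $\|h\|_0+|\by-\bx|\le\eta$. Then $L_\alpha(h)=\ell_{\sigma\alpha}(\by)$ whenever $|\alpha|\le\delta\log(1/\eta)$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:wave}(i), $L_\alpha(h)=\ell_\beta(\by)$ for some arc $\beta$ of the same type. By \eqref{e:lip}, $|\ell_\beta(\bx)-\ell_{\sigma\alpha}(\bx)|\le C\eta\log(1/\eta)$. So $\beta=\sigma\alpha$ by \eqref{e:match}.
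\end{proof}

Let $P$ be a smooth map from a neighbourhood of $\bx$ to $\bigoplus_aT_{p_a}N$, with $P(\bx)=0$. We say that $P$ has \emph{order} $m$ if, for every arc $\alpha$ of $N$,
\begin{equation}\label{e:order}
\ell_{\sigma\alpha}(\by)-L_\alpha(P(\by))=O(|\by-\bx|^m).
\end{equation}
By Lemma \ref{l:dist}, applied to both manifolds, the derivatives of the left side are bounded near $\bx$ uniformly in $\alpha$. So \eqref{e:order} then holds with a constant independent of $\alpha$. The map $P=0$ has order $1$.

\begin{lemma}\label{l:approx}
Let $P$ have order $m\ge1$, let $k\in\mathbb N$, and let $0<\varepsilon<1/4$. The set of $\by$ that have a partner $h$ with $\|h-P(\by)\|_k\le|\by-\bx|^{m-\varepsilon}$ is thick.
\end{lemma}

\begin{proof}
Put $\kappa=\min(\varepsilon,\delta)/(4m)$. Take $K$ from Lemma \ref{l:absorb}, increased so that
\[
(m-\varepsilon/2)(1-k/K)>m-\varepsilon.
\]
By \eqref{e:thick}, it suffices to consider $\by$ with $r=|\by-\bx|>0$ small, and a partner $h$ with $\|h\|_K$ small. Then $\eta=\|h-P(\by)\|_0$ is small as well.

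Suppose that $\eta\ge r^{m-\varepsilon/2}$. Then $r\le\eta^{1/m}$ and $r^m\le\eta^{1+\varepsilon/(2m)}$. In particular $|P(\by)|\le\eta^\kappa$ and $\|h\|_0+r\le C\eta^{1/m}$. Lemma \ref{l:match} therefore applies to all arcs with $|\alpha|\le\kappa\log(1/\eta)$. For these arcs, \eqref{e:order} gives
\[
|L_\alpha(h)-L_\alpha(P(\by))|\le Cr^m\le\eta^{1+\kappa}.
\]
This contradicts Lemma \ref{l:absorb} for the perturbation $h-P(\by)$ and $\bw=P(\by)$. Hence $\eta<r^{m-\varepsilon/2}$. Interpolation with the $C^K$ bound finishes the proof.
\end{proof}

The next lemma says that, at each order, the competitor only moves its sensors.

\begin{lemma}\label{l:step}
If $P$ has order $m\ge1$, there is a homogeneous polynomial map $Q$ of degree $m$ in $\by-\bx$ such that $P+Q$ has order $m+1$.
\end{lemma}

\begin{proof}
Let $R_\alpha$ be the term of degree $m$ in the Taylor series at $\bx$ of the left side of \eqref{e:order}. Its coefficients are bounded uniformly in $\alpha$, and so is the constant in the remainder $O(|\by-\bx|^{m+1})$. Put
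\[
\theta_1=\theta\min(1/2,\,c_0\delta/2),
\]
and fix $0<\varepsilon<\theta_1/2$, so that $\varepsilon<1/4$. Let $S$ be the thick set given by Lemma \ref{l:approx} with $k=2$. For $\by\in S$, let $h_\by$ be the corresponding partner minus $P(\by)$.

Let $r$ be small, $T_r=\frac\delta2\log(1/r)$, and $\by\in S$ with $|\by-\bx|\le r$. Lemma \ref{l:match} applies to all $|\alpha|\le T_r$. The error in Lemma \ref{l:taylor} is then at most $CT_r\,r^{m+1-2\varepsilon}$. Consequently
\begin{equation}\label{e:lin}
\|h_\by\|_2\le r^{m-\varepsilon},\qquad|I_\alpha h_\by-R_\alpha(\by-\bx)|\le Cr^{m+1/2}\quad\text{for }|\alpha|\le T_r.
\end{equation}

Let $\Lambda$ be the linear form that extracts one fixed coefficient of a homogeneous polynomial of degree $m$. Choose points $w_i$ in the open unit ball whose evaluations form a basis of the dual of this space of polynomials. Since $S$ is thick, there are $\by_i\in S$ with $\by_i=\bx+rw_i+o(r)$. Hence there are coefficients $c_i(r)$, bounded as $r\to0$, such that
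\[
\Lambda R=r^{-m}\sum_ic_i(r)R(\by_i-\bx)
\]
for all homogeneous polynomials $R$ of degree $m$. The solenoidal perturbation $h^r=r^{-m}\sum_ic_i(r)h_{\by_i}$ satisfies, by \eqref{e:lin},
\begin{equation}\label{e:hr}
\|h^r\|_2\le Cr^{-\varepsilon},\qquad|I_\alpha h^r-\Lambda R_\alpha|\le Cr^{1/2}\quad\text{for }|\alpha|\le T_r.
\end{equation}

Apply Lemma \ref{l:trunc}(i) to a small multiple of $r^\varepsilon(h^r-h^{r/2})$. This gives $\|h^r-h^{r/2}\|_0\le Cr^{\theta_1-\varepsilon}$. By interpolation,
\[
\|h^r-h^{r/2}\|_1\le Cr^{\theta_1/2-\varepsilon}.
\]
So, along $r=2^{-j}$, the perturbations $h^r$ converge in $C^1$ to a solenoidal perturbation $h^\Lambda$. By \eqref{e:hr}, $I_\alpha h^\Lambda=\Lambda R_\alpha$ for \emph{every} arc $\alpha$. The right side is bounded in $\alpha$, so the tensor part of $h^\Lambda$ vanishes by Lemma \ref{l:trunc}(ii).

Doing this for every coefficient, we obtain a homogeneous polynomial map $Q$ with values in $\bigoplus_aT_{p_a}N$ such that $R_\alpha=I_\alpha Q$ for all $\alpha$. Since
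\[
L_\alpha(P+Q)=L_\alpha(P)+I_\alpha Q+O(|\by-\bx|^{m+1}),
\]
the map $P+Q$ has order $m+1$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

By Lemma \ref{l:step} and Borel's lemma, there is a smooth map $P=(P_1,P_2,P_3)$ that has order $m$ for every $m$. Thus
\begin{equation}\label{e:flat}
\ell_{\sigma\alpha}(\by)-L_\alpha(P(\by))\quad\text{is flat at $\bx$, for every }\alpha.
\end{equation}

We first determine the structure of $P$. Let $\{a,b,c\}=\{1,2,3\}$ with $a<b$. Choose arcs of type $(a,b)$ for which the forms $\bv\mapsto I_\alpha\bv$ are a basis of the dual of $T_{p_a}N\oplus T_{p_b}N$. The differentials of the corresponding functions $\bv\mapsto L_\alpha(\bv)$ remain a basis near $\bv=0$. The lengths $\ell_{\sigma\alpha}$ do not depend on $y_c$. Differentiating \eqref{e:flat} in $y_c$ therefore shows that $\partial_{y_c}P_a$ and $\partial_{y_c}P_b$ are flat at $\bx$.

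It follows that the Taylor series of each $P_a$ involves only $y_a$. Freezing the other variables changes $P$ by a flat map, so we may assume $P_a=P_a(y_a)$. Put $\phi_a=\exp_{p_a}\circ P_a$.

Now differentiate \eqref{e:flat} once in $y_a$ at $\bx$, for arcs with an endpoint at $p_a$. The transpose of $(d\phi_a)_{x_a}$ sends the direction of $\alpha$ at $p_a$ to that of $\sigma\alpha$ at $x_a$. Both families of directions are dense in their unit spheres, by (G2) and because $\sigma$ is onto. So this transpose preserves norms and is surjective. Hence $\phi_a$ is a local diffeomorphism.

Fix $t>0$ and $a<b$, and consider the smooth function
\[
G(\by)=H_g(t,y_a,y_b)-H_{g_0}(t,\phi_a(y_a),\phi_b(y_b)).
\]
By Duhamel's formula, there is $k$ such that $\|H_{g_0+f}(t)-H_{g_0}(t)\|_{L^\infty}\le C\|f\|_{C^k}$ for all $f$ small in $C^k$. So if $h$ is a partner of $\by$ with $\|h\|_k$ small, then $|G(\by)|\le C\|h-P(\by)\|_k$. By Lemma \ref{l:approx}, for every $m$ we have $G(\by)=O(|\by-\bx|^{m-1/8})$ on a thick set.

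This forces $G$ to be flat at $\bx$. Otherwise its first nonzero Taylor term, of degree $j$ say, is nonzero at some vector $w$. Evaluating $G$ at points $\bx+rw+o(r)$ of the thick set for $m=j+1$ gives a contradiction.

Theorem \ref{t:jets} now provides an isometry $(M,g)\to(N,g_0)$ that sends $\bx$ to $\bp$. But $(N,g_0,\bp)$ was chosen so that no such isometry exists. Hence $Z_0$ is null. \qed

\section{Stable determination of the metric}

We prove Theorem \ref{t:stab} for every separated triple $\bx\notin Z$. We use Section \ref{s:xray} with $(N,g_0,\bp)=(M,g,\bx)$. Let $\epsilon(g',\bx')$ be the maximum of the three norms $\|\cdot\|_*$ in the statement.

\subsection{The local estimate}

Put $\kappa=\min(\delta,\delta_1,1/2)$, where $\delta_1$ works in Lemma \ref{l:wave}(ii) for the three pairs of points. We claim that if $h=(f,\bv)$ is smooth, solenoidal and small in $C^K$, with $K$ large enough, then
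\begin{equation}\label{e:local}
\|h\|_0\le\epsilon(g+f,\bx+\bv)^{\frac1{2n+4}}.
\end{equation}
Suppose not, and put $\eta=\|h\|_0$ and $\tau=\eta^2$. Then $\epsilon(g+f,\bx+\bv)\le\tau^{n+2}$.

Let $|\alpha|\le\kappa\log(1/\eta)$. By \eqref{e:lip}, $L_\alpha(h)\le2|\alpha|\le\delta_1\log(1/\tau)$. Lemma \ref{l:wave}(ii) gives an arc $\beta$ of the same type with $\big|L_\alpha(h)-|\beta|\big|\le C\eta^2$. By \eqref{e:lip} and \eqref{e:match}, $\beta=\alpha$. Thus
\[
|L_\alpha(h)-L_\alpha(0)|\le C\eta^2\le\eta^{1+\kappa}
\]
for all these arcs. This contradicts Lemma \ref{l:absorb} with $\bw=0$, and proves \eqref{e:local}.

\subsection{Proof of Theorem \ref{t:stab}}

Suppose that the estimate fails with $C=i$ for some $(g_i,\bx_i)\in\mathcal K\times M^3$, for every $i\in\mathbb N$. Its left side is bounded on $\mathcal K\times M^3$, so $\epsilon(g_i,\bx_i)\to0$. Passing to a subsequence, we may assume that $(g_i,\bx_i)$ converges to some $(g',\bx')\in\mathcal K\times M^3$.

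The heat kernel depends continuously on the metric and on the points. It also depends continuously on the wave data in the norm $\|\cdot\|_*$, because
\[
H_g(s,x,y)=\frac1{\sqrt{4\pi s}}\int_\R\frac t{2s}\,e^{-t^2/4s}\,W_g(t,x,y)\,dt.
\]
Therefore $\cH(g',\bx')=\cH(g,\bx)$, and Theorem \ref{t:main} gives an isometry between the two configurations. After pulling back by it, $(g_i,\bx_i)\to(g,\bx)$. By (X2), the estimate \eqref{e:local} applies to these pairs for large $i$. This contradicts their choice. \qed

\end{document}
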